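\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\Var{\mathrm{Var}}
\def\near{\mathrm{near}}
\def\far{\mathrm{far}}

\begin{document}
\title{Constructing the Dynamics of the Three-Dimensional Edwards Polymer by Ornstein--Uhlenbeck Smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a meaning to the Langevin equation of the Edwards polymer in dimension three, a stochastic heat equation with a Dirac self-repulsion. For every value of the coupling constant, the stationary solutions of the mollified equations converge in law to an ergodic Markov process, which does not depend on the mollifier. This process is also the scaling limit of the bead-spring chain with weak excluded volume.

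The same proof shows that the Dirichlet form of the three-dimensional polymer measure is irreducible, which answers a question of Albeverio, Kusuoka, Liang and Nakashima.
\end{abstract}
\maketitle

\section{Introduction}

Edwards \cite{Edwards} proposed to describe a polymer in a good solvent by a Brownian path $X:[0,1]\to\R^3$ weighted by
\[
\exp\Bigl(-g\iint_{x<y}\delta_0\bigl(X(y)-X(x)\bigr)\,dx\,dy\Bigr),\qquad g\ge0 .
\]
The exponent diverges, even after its mean has been subtracted. The corresponding probability measure $\nu$ was nevertheless constructed by Westwater \cite{West1,West3}, and then in a simpler way by Bolthausen \cite{Bolt}. For $g>0$, it is singular with respect to the Wiener measure \cite{West3}.

In polymer physics, the motion of the chain is described, when hydrodynamic effects are neglected, by the Rouse equation with excluded volume, see \cite{DoiEdwards}:
\begin{equation}\label{eq:formal}
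\partial_tX_t(x)=\partial_x^2X_t(x)-g\int_0^1\nabla\delta_0\bigl(X_t(x)-X_t(y)\bigr)\,dy+\sqrt2\,\dot W_t(x),
\end{equation}
where $\dot W$ is an $\R^3$-valued space-time white noise. For $g=0$, this is a random string in the sense of Funaki \cite{Funaki}. For $g>0$, the force is a distribution evaluated along the unknown itself, and the equation has no classical meaning.

The dynamical results available so far rest on Dirichlet forms. They use the Cameron--Martin gradient, whereas \eqref{eq:formal} corresponds to the $L^2$ gradient. In dimension two, Albeverio, Hu, R\"ockner and Zhou \cite{AHRZ} built in this way an ergodic diffusion that preserves the polymer measure. In dimension three, the closest work to ours is that of Albeverio, Kusuoka, Liang and Nakashima \cite{AKLN}, who proved that the form is closable and thus obtained a $\nu$-symmetric diffusion. They state its irreducibility as an open problem, and they point out that an approach through stochastic PDEs is missing. To our knowledge, no regularized dynamics was known to converge in dimension three, for either gradient.

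Our starting point comes from mean-field games. In \cite{Delarue}, Delarue represents a population by a square-integrable function $X$ of a label, the state of the population being $\mu=\mathrm{Leb}\circ X^{-1}$, and he forces $X$ by an infinite-dimensional Ornstein--Uhlenbeck (OU) process. Uniqueness of the equilibrium follows from one estimate: a vector field on $L^2$, written in mild form by means of the OU semi-group, has a Lipschitz constant that does not depend on the dimension. Now, \eqref{eq:formal} has the structure of the forward equation in \cite{Delarue}, with the local coupling $-g\nabla\mu_t(X_t(x))$ as drift. We use the same kind of vector field, and the same kind of estimate, to remove the singularity of this coupling.

Our main result is that, for every $g\ge0$, the stationary solutions of the mollified versions of \eqref{eq:formal} converge in law, with no counterterm in the equation. The limit is an ergodic Markov process, reversible for $\nu$, and it also describes long bead-spring chains. Convergence and ergodicity hold for the Cameron--Martin gradient as well, which settles the question of \cite{AKLN}.

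The proof lowers the mollification scale continuously. At each scale, the OU semi-group provides a vector field with a small Lipschitz constant, whose flow accounts for the change in the Gibbs measure up to a small change of density. Both errors are integrable over the scales. Several ingredients are borrowed. Differentiation with respect to a cutoff is at the core of \cite{Bolt}. Transport along a flow goes back to Moser \cite{Moser}; Lipschitz maps were derived from heat flows in \cite{KimMilman} and from renormalization flows in \cite{Shenfeld}, and approximate transport maps were used for random matrices in \cite{BFG}. Barashkov and Gubinelli \cite{BG} represented the singular $\Phi^4_3$ measure by a density with respect to a shifted Gaussian measure. Our comparison of resolvents follows the variational approach of Mosco \cite{Mosco}.

The convergence obtained here is in law and at equilibrium. We do not prove pathwise uniqueness, nor convergence from every deterministic initial condition, nor a spectral gap.

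Section \ref{se:model} introduces the mollified dynamics, and Section \ref{se:main} contains the statements. The flow is constructed in Section \ref{se:flow}. Section \ref{se:dyn} draws the consequences for the dynamics.

\section{Mollified Edwards dynamics}\label{se:model}

\subsection{The polymer measure}
Let $C_0$ be the space of continuous paths from $[0,1]$ to $\R^3$ starting from $0$, and let $p_s$ be the centered Gaussian density on $\R^3$ with covariance $s\,\Id$. For $a>0$, the limit
\begin{equation}\label{eq:Ja}
J^a(X)=\lim_{s\searrow0}\iint_{x+a<y}p_s\bigl(X(y)-X(x)\bigr)\,dx\,dy
\end{equation}
exists almost surely under the Wiener measure $\gamma$, see \cite[Proposition 2.1]{Bolt}. The polymer measure $\nu$ is the weak limit on $C_0$, as $a\searrow0$, of the probability measures proportional to $\exp(-gJ^a)\gamma$. We refer to \cite[Section 1.1]{AKLN} for an account of this construction. We shall only use \eqref{eq:Ja}.

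\subsection{Strings and chains}
We treat continuous and discrete polymers together. Let $N\in\{1,2,\dots,\infty\}$. We set $I_\infty=[0,1]$ and, for $N<\infty$, $I_N=\{1/N,\dots,1\}$. Integrals over $I_N$ are taken with respect to the uniform probability measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $H_N=L^2(I_N;\R^3)$. For $N<\infty$, we embed $H_N$ in $H=H_\infty$ by $h\mapsto h\circ\pi$, with $\pi(x)=\lceil Nx\rceil/N$, and we put $h(0)=0$ and $h'(x)=N(h(x)-h(x-1/N))$. For $N=\infty$, $\pi$ is the identity.

Let $H^1$ be the space of functions with $h(0)=0$ and finite norm $\|h'\|$, and let $A$ be the operator associated with the quadratic form $\|h'\|^2$. Thus $-A$ is the Laplacian with a Dirichlet condition at $0$ and a Neumann condition at $1$. The Gaussian measure $\gamma=\mathcal N(0,A^{-1})$ is the law of a Brownian motion restricted to $I_N$. On each coordinate, the eigenfunctions and eigenvalues of $A$ are, for $N<\infty$ and $1\le j\le N$,
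\begin{equation}\label{eq:eigen}
x\mapsto\sin\frac{(2j-1)\pi Nx}{2N+1},\qquad 4N^2\sin^2\frac{(2j-1)\pi}{4N+2}\ \ge\ cj^2 ,
\end{equation}
and their limits give those of the case $N=\infty$. The heat semi-group $S_t=e^{-tA}$ is a contraction of $L^\infty$, of $H_N$ and of $H^1$. Moreover,
\begin{equation}\label{eq:basic}
\|(S_th)'\|\le t^{-1/2}\|h\|,\qquad \int_{x\le 1-u}|h(x+u)-h(x)|^2dx\le u^2\|h'\|^2,\quad u\in I_N .
\end{equation}

We call $\cC$ the space of bounded functions on $H_N$ with a bounded and continuous Fr\'echet derivative $Df$. For $M\in\{\Id,A^{-1}\}$, we let $|Df|_M=\|M^{1/2}Df\|\le C\|Df\|$. This is the norm of $Df$ as a linear form on $H_N$ if $M=\Id$, and on $H^1$ if $M=A^{-1}$.

\subsection{Standing assumptions and mollified problem}\label{sse:moll}
\noindent\textbf{Assumption (A).} The function $\phi$ on $\R^3$ is even, non-negative and in the Schwartz class, with $\int\phi=g$. The parameters satisfy $1/N\le\eps\le1$. Either $M=\Id$, or $M=A^{-1}$ and $N=\infty$.
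\smallskip

For $\eps>0$, let $\phi_\eps=\eps^{-3/2}\phi(\cdot/\sqrt\eps)$ and $V(X)=\frac12\iint\phi_\eps(X(x)-X(y))\,dx\,dy$. The mollified equation is
\begin{equation}\label{eq:sde}
dX_t=-M\bigl(AX_t+DV(X_t)\bigr)dt+\sqrt2\,M^{1/2}dW_t ,
\end{equation}
with $W$ a cylindrical Wiener process on $H_N$. For $M=\Id$ and $N=\infty$, it is \eqref{eq:formal} with $\phi_\eps$ in place of $g\delta_0$.

Since $DV$ is bounded and Lipschitz continuous, \eqref{eq:sde} is well posed. It is reversible for the probability measure $\nu^{N,\eps}\propto e^{-V}\gamma$, and its Dirichlet form is the closure of $\cC\ni f\mapsto\int|Df|_M^2\,d\nu^{N,\eps}$. Indeed, the diffusion associated with this closure is a weak solution of \eqref{eq:sde}, see \cite{AR}. We denote by $X^{N,\eps}$ the stationary solution and by $(\cQ^{N,\eps}_t)_{t\ge0}$ its semi-group.

\section{Main results}\label{se:main}

Assumption \textbf{(A)} is in force from now on. There is no restriction on the size of $g$.

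\subsection{Convergence of the mollified dynamics}
For $N=\infty$ and $f\in\cC$, let $\cE(f)=\int|Df|_M^2\,d\nu$.

\begin{theorem}\label{thm:conv}
The form $(\cE,\cC)$ is closable in $L^2(\nu)$. Let $(\cQ_t)_{t\ge0}$ be the semi-group of its closure. As $\eps\searrow0$, $X^{\infty,\eps}$ converges in law in $C([0,\infty)\times[0,1];\R^3)$ to the stationary reversible Markov process with marginal law $\nu$ and semi-group $(\cQ_t)_{t\ge0}$. In particular, the limit depends on $\phi$ only through $g$.
\end{theorem}

For $M=\Id$, we call the limit the \emph{dynamical Edwards model}. For $M=A^{-1}$, closability is due to \cite{AKLN}, and the limit is the diffusion constructed there. To see that the two closures agree, approximate $f\in\cC$ by composing it with spectral projections of $A$ and mollifying, and approximate continuous linear forms on $C_0$ by linear forms on $H$.

\subsubsection*{Comparison with the free string}
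As $\nu$ is singular for $g>0$, the limit cannot be deduced from the stationary free string by a change of measure. A regular change of variables removes this obstruction.

\begin{theorem}\label{thm:map}
There exist a $C^1$ diffeomorphism $T$ of $H$, with $T$ and $T^{-1}$ Lipschitz continuous, and a probability density $\rho\in L^1(\gamma)$, such that $\nu=(\rho\gamma)\circ T^{-1}$.
\end{theorem}

\subsection{Ergodicity}

\begin{theorem}\label{thm:erg}
For every $K>0$, there exists $C$, depending only on $K$ and $\phi$, such that, for any bounded Borel function $f$ and any $t\ge2$,
\[
\Var_\nu(\cQ_tf)\le C(\log t)^{-K}\|f\|_\infty^2 .
\]
The same bound holds for $(\nu^{N,\eps},\cQ_t^{N,\eps})$, uniformly in $N$ and $\eps$. In particular, for both choices of $M$, the closure of $\cE$ is irreducible: it vanishes only on constants.
\end{theorem}

The last assertion, with $M=A^{-1}$, is the problem left open in \cite{AKLN}.

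\subsection{Interpretation as the limit of a particle system}
Consider $N$ beads in $\R^3$, linked by springs and repelling each other weakly:
\begin{equation}\label{eq:chain}
d\xi^i_\tau=\bigl(\xi^{i+1}_\tau-2\xi^i_\tau+\xi^{i-1}_\tau\bigr)d\tau-\frac1{\sqrt N}\sum_{j=1}^N\nabla\phi\bigl(\xi^i_\tau-\xi^j_\tau\bigr)d\tau+\sqrt2\,dB^i_\tau,\quad 1\le i\le N.
\end{equation}
Here $\xi^0=0$, $\xi^{N+1}=\xi^N$, and the $B^i$ are independent Brownian motions. The process $X_t(i/N)=N^{-1/2}\xi^i_{N^2t}$ solves \eqref{eq:sde} with $M=\Id$ and $\eps=1/N$.

\begin{theorem}\label{thm:chain}
Let $M=\Id$. As $N\to\infty$ and $\eps\to0$ with $\eps\ge1/N$, the linear interpolation of $X^{N,\eps}$ converges in law in $C([0,\infty)\times[0,1];\R^3)$ to the dynamical Edwards model. This applies to the rescaled stationary solution of \eqref{eq:chain}.
\end{theorem}

\section{Transport across scales and proof of Theorem \ref{thm:map}}\label{se:flow}

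\subsection{Road map}
Fix $N$ and $\eps$. When $N=\infty$, we also allow $\eps=0$, with $\phi_0=g\delta_0$. A \emph{weight} is a symmetric Borel function from $I_N^2$ to $[0,1]$. We fix a weight $w$, which will be $1$ except in Subsection \ref{sse:endmap}. For $s\ge\eps$ with $s>0$, let
\[
k_s=\phi_\eps*p_{s-\eps},\qquad V_s(X)=\frac12\iint w(x,y)\,k_s\bigl(X(x)-X(y)\bigr)dx\,dy,\qquad \nu_s=\frac{e^{-V_s}\gamma}{\gamma(e^{-V_s})} .
\]
Then $\partial_sk_s=\frac12\Delta k_s$. The Fourier transform of $s^{3/2}k_s(\sqrt s\,\cdot)$ is $\hat\phi(\sqrt\theta\,\cdot)e^{-(1-\theta)|\cdot|^2/2}$ with $\theta=\eps/s\in[0,1]$, and these functions form a bounded subset of the Schwartz space. Hence
\begin{equation}\label{eq:kernel}
|\nabla^jk_s(z)|\le Cs^{-(3+j)/2}\psi(z/\sqrt s),\quad 0\le j\le 5,\qquad \psi(z)=(1+|z|)^{-4}.
\end{equation}

\subsubsection*{Conventions}
Unless otherwise stated, $s\in[\eps,1]$ and $s>0$. Constants $C,c>0$ may change from line to line, and never depend on $N,\eps,w,s$. We denote by $\omega(s)$ any quantity of the form $C\exp(-s^{-c})$, and we put $L=\log(e/s)$. For a random variable $Z$ and a number $z>0$, we write
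\[
Z\prec z\quad\text{if}\quad \|Z\|_{L^p(\gamma)}\le C(pL)^Cz\ \text{ for all }p\ge2,
\]
uniformly in all the parameters. This relation is stable under products, positive powers, sums and integrals. Markov's inequality with $p=s^{-\eta/(2C)}$ shows that, for each $\eta>0$,
\begin{equation}\label{eq:tail}
Z\prec z\quad\Longrightarrow\quad\gamma\bigl(|Z|>s^{-\eta}z\bigr)\le\omega(s),
\end{equation}
with constants depending on $\eta$. We fix a smooth non-increasing function $\vartheta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set
\[
\lambda=s^{-1/40},\qquad \ell=\lambda s,\qquad\alpha=1/300 .
\]

\subsubsection*{The vector field}
For a weight $\tilde w$, let
\[
U_s[\tilde w](X)=\frac s4\iint\tilde w(x,y)\,\Delta k_s\bigl(X(x)-X(y)\bigr)dx\,dy .
\]
Then $s\partial_sV_s=U_s[w]=U_s^\near+U_s^\far$, where $U_s^\near$ has weight $w(x,y)\vartheta(|x-y|/\ell)$ and $U_s^\far$ has the complementary weight. Let $(\cP_t)_{t\ge0}$ be the semi-group of the OU process $dZ_t=-AZ_tdt+\sqrt2\,dW_t$. We define
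\begin{equation}\label{eq:F}
F_s=\int_0^{\ell^2}D\cP_tU_s^\near\,dt,\qquad
\tilde R_s=U_s^\far+\cP_{\ell^2}U_s^\near-\langle DV_s,F_s\rangle,\qquad R_s=\tilde R_s-\nu_s(\tilde R_s).
\end{equation}
Since $\cP_t$ is the semi-group of the form $\int\|Df\|^2d\gamma$, we have, for $f\in\cC$,
\[
\int\langle F_s,Df\rangle\,d\gamma=\int\bigl(U_s^\near-\cP_{\ell^2}U_s^\near\bigr)f\,d\gamma .
\]
Applied to $fe^{-V_s}$, this gives $\int\langle F_s,Df\rangle d\nu_s=\int(U_s[w]-\tilde R_s)f\,d\nu_s$. With $f=1$, we see that $U_s[w]$ and $\tilde R_s$ have the same mean under $\nu_s$. As $s\partial_s\nu_s(f)$ is the opposite of the covariance of $U_s[w]$ and $f$ under $\nu_s$, we obtain
\begin{equation}\label{eq:cont}
s\,\partial_s\int f\,d\nu_s=-\int\bigl(\langle F_s,Df\rangle+R_sf\bigr)d\nu_s,\qquad f\in\cC .
\end{equation}
This is a continuity equation with a source. We shall prove that $F_s$ has a small Lipschitz constant and that $R_s$ is small with very high probability.

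\subsection{Estimates under the Wiener measure}
For $a\in[s,2]$ and $m\ge0$, let
\[
O_{a,m}(x)=\frac1a\int_{|y-x|\ge m}\psi\Bigl(\frac{X(x)-X(y)}{\sqrt a}\Bigr)dy,\qquad x\in I_N .
\]
We also put $\bar V_s=V_s-\gamma(V_s)$. The next lemma relies on classical tools, namely Kac's moment formula and the dyadic decomposition of self-intersections, see \cite{LeGall,West1}.

\begin{lemma}\label{lem:occ}
For $a\in[s,2]$ and $m>0$,
\begin{equation}\label{eq:occ}
\|O_{a,0}\|_{L^4}\prec1,\qquad\|O_{a,m}\|_{L^1}\prec(a/m)^{1/2},\qquad\|O_{a,m}\|_{L^2}\prec(a/m)^{1/6},
\end{equation}
the norms being taken on $I_N$. Moreover,
\begin{equation}\label{eq:dens}
\gamma\bigl(e^{-\bar V_s}\bigr)+\bigl\|d\nu_s/d\gamma\bigr\|_{L^2(\gamma)}\le\exp(CL^C).
\end{equation}
\end{lemma}

\begin{proof}
Write $X=B\circ\pi$, with $B$ a Brownian motion. Since $1/N\le s$, we have $\|B\circ\pi-B\|_\infty\prec\sqrt s$. Also,
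\begin{equation}\label{eq:psi}
\psi(z+z')\le\psi(z)(1+|z'|)^4 .
\end{equation}
So $X$ may be replaced by $B$ inside $\psi(\cdot/\sqrt a)$, at the price of one random factor $\prec1$.

\textit{First step.} The convolution of $\psi$ with the Green function of $\R^3$ is bounded. By Kac's formula, $\E[(\int_0^\infty\psi(B_u)du)^n]\le C^nn!$. Seen from a fixed label $x$, both halves of the path are Brownian motions. The first bound in \eqref{eq:occ} follows by scaling and by Jensen's inequality in $x$.

\textit{Second step.} Let $B'$ be an independent copy of $B$, let $f\ge0$, and let $G=\int_0^\infty e^{-u}p_u\,du$, which is in $L^2(\R^3)$. The $n$th moment density of the occupation measure of $B$, killed at an independent exponential time, has norm at most $n!\|G\|_{L^2}^n$ in $L^2(\R^{3n})$. Young's inequality yields
\[
\E\Bigl[\Bigl(\int_0^1\!\!\int_0^1f(B_u-B'_v)\,du\,dv\Bigr)^n\Bigr]\le e^2(n!)^2\|G\|_{L^2}^{2n}\|f\|_{L^1}^n .
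\]
Partition the triangle $\{x<y\}$, up to a null set, into the squares
\[
\square_{n,j}=[(2j-2)2^{-n},(2j-1)2^{-n}]\times[(2j-1)2^{-n},2j\,2^{-n}],\qquad n\ge1,\ 1\le j\le2^{n-1}.
\]
By scaling,
\begin{equation}\label{eq:square}
\Bigl\|\iint_{\square_{n,j}}f\bigl(B(y)-B(x)\bigr)dx\,dy\Bigr\|_{L^p}\le Cp^22^{-n/2}\|f\|_{L^1}.
\end{equation}
If $m\le2a$, the second bound in \eqref{eq:occ} follows from the first one. Otherwise, $|\pi(x)-\pi(y)|\ge m$ implies $|x-y|\ge m/2$, so that only squares with $2^n\le4/m$ contribute. Summing \eqref{eq:square} over them with $f=a^{-1}\psi(\cdot/\sqrt a)$ gives the second bound. The third one follows from $\|\cdot\|_{L^2}\le\|\cdot\|_{L^1}^{1/3}\|\cdot\|_{L^4}^{2/3}$.

\textit{Third step.} Stop the partition at the generation $n_0$ such that $s\le2^{-n_0}<2s$. This leaves $2^{n_0}$ triangles along the diagonal, each contributing at most $Cs^{1/2}$ to $V_s$. We regard them as one more generation. We split each generation in two according to the parity of $j$. Since $1/N\le2^{-n_0}$, we get $n_1\le CL$ groups, and the contributions to $V_s$ within a group are independent and non-negative. By \eqref{eq:kernel} and \eqref{eq:square}, their second moments add up to at most $CL^C$ in each group.

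For $Y\ge0$ and $\theta\ge0$, we have $\E[e^{-\theta(Y-\E Y)}]\le\exp(\theta^2\E[Y^2]/2)$. Using this with $\theta=2n_1$, together with H\"older's inequality over the groups, we get $\gamma(e^{-2\bar V_s})\le\exp(CL^C)$. Since $\gamma(e^{-\bar V_s})\ge1$, this proves \eqref{eq:dens}.
\end{proof}

By \eqref{eq:dens} and the Cauchy--Schwarz inequality, \eqref{eq:tail} remains true when the probability is computed under $\nu_s$.

\subsection{Smoothing by the OU semi-group}
The OU process started from $X$ is Gaussian at time $t$, with mean $S_tX$ and covariance $A^{-1}(1-S_{2t})$. Let $\sigma_t(x,y)$ be the variance of one coordinate of its increment between $x$ and $y$. Then $D\cP_tU_s[\tilde w](X)=S_t\Psi_t(S_tX)$, where
\begin{equation}\label{eq:Psi}
\Psi_t(Y)(x)=\frac s2\int\tilde w(x,y)\,\nabla\Delta k_{s+\sigma_t(x,y)}\bigl(Y(x)-Y(y)\bigr)dy .
\end{equation}

We first prove the Lipschitz estimate. It holds on the whole of $H_N$.

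\begin{lemma}\label{lem:F}
The map $F_s$ is of class $C^1$ on $H_N$ and takes values in $H^1$. For all $X$ and $h$,
\begin{gather*}
\|F_s(X)\|_\infty\le C\lambda^3s,\qquad \|DF_s(X)h\|\le C\lambda^3s^{1/2}\|h\|,\\
\|(DF_s(X)h)'\|\le C\lambda^3s^{1/2}\|h'\|,\qquad\|DF_s(X)h\|\le C\lambda^4s^{3/2}\|h'\| .
\end{gather*}
Moreover, $\tilde R_s\in\cC$ and $|\tilde R_s|+\|D\tilde R_s\|\le Cs^{-2}$. The maps $F$, $DF$, $R$, $DR$ are continuous in $(s,X)$.
\end{lemma}

\begin{proof}
The weight of $U_s^\near$ vanishes for $|x-y|\ge2\ell$. By \eqref{eq:kernel} and \eqref{eq:basic},
\[
\|\Psi_t(Y)\|_\infty\le Cs^{-2}\ell,\qquad \|D\Psi_t(Y)h\|\le Cs^{-5/2}\ell\,\min\bigl(\|h\|,\ell\|h'\|\bigr),
\]
where $D\Psi_t(Y)h$ is a directional derivative. We compose with $S_t$ on both sides and integrate over $t\in[0,\ell^2]$. For the third bound, we use \eqref{eq:basic} and $\int_0^{\ell^2}t^{-1/2}dt=2\ell$. This gives the four inequalities.

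For $t>0$, $S_t$ maps $H_N$ into $L^\infty$, so $S_t\Psi_t(S_t\,\cdot)$ is continuously Fr\'echet differentiable. By dominated convergence, so is $F_s$. Finally,
\begin{equation}\label{eq:G}
\langle DV_s,F_s\rangle(X)=\iint w(x,y)\,\nabla k_s\bigl(X(x)-X(y)\bigr)\cdot F_s(X)(x)\,dx\,dy .
\end{equation}
Since $F_s$ is bounded in $L^\infty$, the remaining claims follow from \eqref{eq:kernel} and dominated convergence.
\end{proof}

For typical paths, we need bounds that take advantage of the variance $\sigma_t$.

\begin{lemma}\label{lem:grad}
Let $\tilde w$ be a weight, $t\in(0,1]$ and $a=s+\sqrt t$. Then
\begin{equation}\label{eq:grad1}
\|D\cP_tU_s[\tilde w]\|\prec s^{1/2}a^{-3/2}.
\end{equation}
If $t\le\ell^2$, we also have
\begin{equation}\label{eq:grad2}
\|D\cP_tU_s^\far\|\prec s\,a^{-2}(a/\ell)^{1/6}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\sqrt t$ and $Y=S_tX$. We write $\asymp$ for a two-sided bound up to constants.

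\textit{First step.} The operators $A^{-1}(1-S_{2t})$ and $(A+t^{-1})^{-1}$ are comparable. Hence
\[
\sigma_t(x,y)\asymp\sup_{h\in H^1}\frac{|h(x)-h(y)|^2}{\|h'\|^2+b^{-2}\|h\|^2}.
\]
Let $x<y$ and $r=\min(y-x,b)$. Since $|h(x)-h(y)|^2\le(y-x)\|h'\|^2$ and $\|h\|_\infty^2\le2\|h\|\|h'\|$, the supremum is at most $Cr$. If $r\ge1/N$, the tent function of half-width $r$ centered at $y$ shows that it is at least $cr$. As $s\ge1/N$,
\begin{equation}\label{eq:sigma}
s+\sigma_t(x,y)\asymp s+\min(|x-y|,b).
\end{equation}
Because $(1-S_t)^2\le1-S_{2t}$, the Gaussian process $Y-X$ has, under $\gamma$, variance at most $Cb$ at each point, and increments of variance at most $C|x-y|$. By \eqref{eq:eigen}, $\gamma(\|Y'\|^2)=\mathrm{Tr}\,S_{2t}\le C/b$. Dudley's entropy bound and Gaussian concentration give
\begin{equation}\label{eq:Y}
\|Y-X\|_\infty\prec\sqrt a,\qquad\|Y'\|\prec b^{-1/2}.
\end{equation}

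\textit{Second step.} For $\|h\|\le1$ and $h_t=S_th$, we have
\[
\langle D\cP_tU_s[\tilde w],h\rangle=\frac s4\iint\tilde w(x,y)\,\nabla\Delta k_{s+\sigma_t(x,y)}\bigl(Y(x)-Y(y)\bigr)\cdot\bigl(h_t(x)-h_t(y)\bigr)dx\,dy .
\]
Say that the pair $(x,y)$ is \emph{close} if $b>s$ and $|x-y|<b$. For all other pairs, $s+\sigma_t(x,y)\asymp a$. By \eqref{eq:kernel} and \eqref{eq:psi}, they contribute at most
\begin{equation}\label{eq:notclose}
Cs\,a^{-2}\bigl(1+2\|Y-X\|_\infty/\sqrt a\bigr)^4\|O_{a,m}\|_{L^2},
\end{equation}
for any $m\ge0$ such that $\tilde w$ vanishes on $\{|x-y|<m\}$. In the setting of \eqref{eq:grad2}, close pairs have weight $0$ and we can take $m=\ell$. So \eqref{eq:grad2} follows from \eqref{eq:occ} and \eqref{eq:Y}. In general we take $m=0$, and \eqref{eq:notclose} is $\prec sa^{-2}\le s^{1/2}a^{-3/2}$.

For close pairs, we use the fact that $\nabla\Delta k_r$ is odd, so that $|\nabla\Delta k_r(z)|\le Cr^{-7/2}|z|$. By \eqref{eq:sigma}, \eqref{eq:basic} and \eqref{eq:Y}, they contribute at most
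\[
Cs\int_{I_N}(s+u)^{-7/2}u^2\,du\ \|Y'\|\,\|h_t'\|\le Cs^{1/2}b^{-1}\|Y'\|\prec s^{1/2}b^{-3/2}.
\]
Such pairs exist only if $b\ge a/2$. This proves \eqref{eq:grad1}.
\end{proof}

\subsection{Analysis of the source term}

\begin{proposition}\label{prop:R}
We have $\bar V_s\prec1$ and $\nu_s(|R_s|>s^\alpha)\le\omega(s)$.
\end{proposition}

\begin{proof}
\textit{First step.} For $f\in\cC$ and a stationary OU process $Z$, we have the martingale representation $f(Z_\tau)=\cP_\tau f(Z_0)+\sqrt2\int_0^\tau\langle D\cP_{\tau-t}f(Z_t),dW_t\rangle$. Applying the Burkholder--Davis--Gundy and Minkowski inequalities and letting $\tau\to\infty$, we get
\[
\|f-\gamma(f)\|_{L^p(\gamma)}^2\le Cp\int_0^\infty\|D\cP_tf\|_{L^p(\gamma;H_N)}^2\,dt,\qquad p\ge2 .
\]
Since $D\cP_{t+1}f=S_t\cP_tD\cP_1f$, the integral over $[1,\infty)$ is at most $C\|D\cP_1f\|^2_{L^p(\gamma;H_N)}$. Now,
\[
\int_0^1\frac{s\,dt}{(s+\sqrt t)^3}\le C,\qquad s+\int_{\ell^2}^1\frac{s\,dt}{(s+\sqrt t)^3}\le\frac C\lambda,\qquad\int_0^{\ell^2}\frac{s^2\ell^{-1/3}\,dt}{(s+\sqrt t)^{11/3}}\le\frac C{\lambda^{1/3}} .
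\]
Therefore, by Lemma \ref{lem:grad},
\[
U_s[w]-\gamma(U_s[w])\prec1,\qquad \cP_{\ell^2}U_s^\near-\gamma(U_s^\near)\prec\lambda^{-1/2},\qquad U_s^\far-\gamma(U_s^\far)\prec\lambda^{-1/6}.
\]
Since $V_s=V_1-\int_s^1U_r[w]\,dr/r$ and $V_1$ is bounded, the first estimate gives $\bar V_s\prec1$.

\textit{Second step.} Let $m=s^{4/5}$. Split \eqref{eq:G} into $G_1+G_2$, according to whether $|x-y|\ge m$ or not. By \eqref{eq:kernel}, \eqref{eq:occ} and Lemma \ref{lem:F},
\[
|G_1|\le Cs^{-1}\|F_s\|_\infty\|O_{s,m}\|_{L^1}\prec\lambda^3(s/m)^{1/2}=s^{1/40}.
\]
As for $G_2$, we have, everywhere on $H_N$ and for any $h\in H^1$,
\begin{align*}
|\langle DG_2,h\rangle|&\le Cs^{-5/2}\|F_s\|_\infty\,m^2\|h'\|+Cs^{-2}m\,\|DF_s\,h\|\\
&\le C\bigl(\lambda^3s^{1/10}+\lambda^4s^{3/10}\bigr)\|h'\|\le Cs^{1/40}\|h'\| .
\end{align*}
As $H^1$ is the Cameron--Martin space of $\gamma$, Gaussian concentration gives $G_2-\gamma(G_2)\prec s^{1/40}$.

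\textit{Third step.} Altogether, $\tilde R_s-\gamma(\tilde R_s)\prec s^{1/240}$. By \eqref{eq:tail} under $\nu_s$, the event $\{|\tilde R_s-\gamma(\tilde R_s)|>s^{1/250}\}$ has $\nu_s$-probability at most $\omega(s)$. Since $|\tilde R_s|\le Cs^{-2}$, it follows that $|\nu_s(\tilde R_s)-\gamma(\tilde R_s)|\le Cs^{1/250}$. This proves the claim for small $s$. The other values of $s$ are absorbed in the constants.
\end{proof}

\subsection{The flow}
Let $(T_s)_s$ solve $s\partial_sT_s=-F_s\circ T_s$, with $T_1=\Id$. These are $C^1$ diffeomorphisms of $H_N$. By Lemma \ref{lem:F} and Gronwall's lemma, for $s\le\delta\le1$ and $X\in H_N$,
\begin{equation}\label{eq:T}
\|T_sX-T_\delta X\|_\infty\le C\delta^{9/10},\qquad e^{-C\delta^{2/5}}\le\frac{\|DT_s(X)h\|}{\|DT_\delta(X)h\|}\le e^{C\delta^{2/5}} .
\end{equation}
Each $DT_s(X)$ is also an isomorphism of $H^1$, and the second estimate holds in the norm of $H^1$ as well.

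If $\eps=0$, the maps $T_s$ and $T_s^{-1}$ and the operators $(DT_s)^{\pm1}$ converge uniformly as $s\searrow0$, for the same reason. The limit $T_0$ is a bi-Lipschitz $C^1$ diffeomorphism, it maps $C_0$ into itself, and the above properties extend to $s=0$.

For $s>0$, we claim that
\begin{equation}\label{eq:push}
\nu_s=\hat\nu_s\circ T_s^{-1},\qquad\text{where}\quad\hat\nu_s=\rho_s\nu_1,\quad\rho_s=\exp\Bigl(\int_s^1R_r\circ T_r\,\frac{dr}r\Bigr).
\end{equation}
Indeed, given $f\in\cC$, define $f_r\in\cC$ for $r\in[s,1]$ by $f_r\circ T_r=(f\circ T_s)\rho_s/\rho_r$. Then $r\partial_rf_r=\langle F_r,Df_r\rangle+R_rf_r$. By \eqref{eq:cont}, $\nu_r(f_r)$ does not depend on $r$. Comparing $r=s$ and $r=1$ gives \eqref{eq:push}.

We now show that the densities $\rho_s$ are almost constant in $s$, outside a set that can be cut off at a very small cost in energy.

\begin{lemma}\label{lem:cut}
For $s\le\delta\le1$, there exists $\chi_{s,\delta}\in\cC$, with values in $[0,1]$ and non-decreasing in $s$, such that
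\begin{gather}
|\log(\rho_s/\rho_\delta)|\le C\delta^\alpha\quad\text{on }\{\chi_{s,\delta}>0\},\label{eq:cut1}\\
\int\bigl(|1-\chi_{s,\delta}|^2+\|D\chi_{s,\delta}\|^2\bigr)d\hat\nu_q\le\omega(\delta),\qquad q\in[\eps,\delta],\ q>0 .\label{eq:cut2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\beta\ge0$ be a $C^1$ function on $\R$ that vanishes on $[-1,1]$, with $|\beta'|\le1$ and $\beta(z)\ge|z|-2$. For $q,r\in[s,\delta]$, let
\[
\Lambda_{q,r}=\Bigl|\int_q^r\tau^\alpha\beta\bigl(\tau^{-\alpha}R_\tau\circ T_\tau\bigr)\frac{d\tau}\tau\Bigr|,\qquad\chi_{s,\delta}=\vartheta\bigl(\delta^{-\alpha}\Lambda_{s,\delta}\bigr).
\]
We have $|\log(\rho_q/\rho_r)|\le\Lambda_{q,r}+2\delta^\alpha/\alpha$, which proves \eqref{eq:cut1}.

Assume first that $q\in[s,\delta]$, and let $E_r=\{|R_r\circ T_r|>r^\alpha,\ \Lambda_{q,r}\le2\delta^\alpha\}$. On this set, $\rho_q\le C\rho_r$. Hence $\hat\nu_q(E_r)\le\omega(r)$, by \eqref{eq:push} and Proposition \ref{prop:R}. We claim that
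\begin{equation}\label{eq:cut3}
1-\chi_{s,\delta}+\|D\chi_{s,\delta}\|\le C\delta^{-\alpha}\int_s^\delta\mathbf 1_{E_r}\,r^{-3}dr .
\end{equation}
Recall that $R_r\circ T_r$ and its derivative are bounded by $Cr^{-2}$. The bound on $D\chi_{s,\delta}$ follows, because $D\chi_{s,\delta}$ vanishes unless $\Lambda_{s,\delta}\le2\delta^\alpha$. Next,
\[
\delta^\alpha(1-\chi_{s,\delta})\le\min(\Lambda_{q,s},\delta^\alpha)+\min(\Lambda_{q,\delta},\delta^\alpha)=\int_s^\delta\mathbf 1_{\{\Lambda_{q,r}<\delta^\alpha\}}\,r^\alpha\beta\bigl(r^{-\alpha}R_r\circ T_r\bigr)\frac{dr}r ,
\]
which completes the proof of \eqref{eq:cut3}. Minkowski's inequality gives \eqref{eq:cut2}.

Assume now that $q<s$. On $\{\chi_{q,s}>0\}$, we have $\rho_q\le C\rho_s$, and we use \eqref{eq:cut2} for $\hat\nu_s$. By the first case, the complement has $\hat\nu_q$-measure at most $\omega(s)$, and the integrand is bounded by $Cs^{-6}$. Since $s^{-6}\omega(s)\le\omega(\delta)$ after a change of constants, the proof is complete.
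\end{proof}

\subsection{End of the proof of Theorem \ref{thm:map}}\label{sse:endmap}
By Lemma \ref{lem:cut},
\begin{equation}\label{eq:TV}
\|\rho_s-\rho_\delta\|_{L^1(\nu_1)}\le C\delta^\alpha,\qquad s\le\delta .
\end{equation}
Let $\eps=0$. Then $\rho_s$ has a limit $\rho_0$ in $L^1(\nu_1)$. We set $\hat\nu_0=\rho_0\nu_1$, $\nu_0=\hat\nu_0\circ T_0^{-1}$ and $\chi_{0,\delta}=\lim_{s\searrow0}\chi_{s,\delta}$. Estimate \eqref{eq:cut2} extends to $q=0$. Estimates \eqref{eq:TV} and \eqref{eq:cut1} extend to $s=0$, the latter almost everywhere, and so does the bound on $1-\chi_{s,\delta}$ in \eqref{eq:cut2}.

It remains to identify $\nu_0$. We indicate the weight by a superscript, and we call $\mathbf d$ the bounded Lipschitz distance between probability measures on $C_0$. By \eqref{eq:T} and \eqref{eq:TV}, $\mathbf d(\nu_0^w,\nu_\delta^w)\le C\delta^\alpha$, uniformly in $w$. For $w_a=\mathbf 1_{\{|x-y|>a\}}$, \eqref{eq:Ja} and bounded convergence show that $\nu_0^{w_a}\propto\exp(-gJ^a)\gamma$. Since $|V_\delta^{w_a}-V_\delta^1|\le Ca\delta^{-3/2}$, we get
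\[
\mathbf d(\nu_0^{w_a},\nu_0^1)\le C\delta^\alpha+Ca\delta^{-3/2}.
\]
Letting $a$ and then $\delta$ tend to $0$, we find $\nu_0^1=\nu$. Theorem \ref{thm:map} follows, with $T=T_0$ and $\rho=\rho_0\,d\nu_1/d\gamma$. \qed

\section{Proofs of Theorems \ref{thm:conv}, \ref{thm:erg} and \ref{thm:chain}}\label{se:dyn}

We now take $w=1$. For $r\in[\eps,1]$, including $r=0$ if $\eps=0$, let $\cE_r(f)=\int|Df|_M^2\,d\nu_r$. Thus $\cE_\eps$ is the form of \eqref{eq:sde} if $\eps>0$, and it is $\cE$ if $\eps=0$.

\subsection{Comparison of the Dirichlet forms}
Composition with $T_r$ is a bijection of $\cC$. For $u\in\cC$, we may thus define
\[
\Gamma_r(u)=|D(u\circ T_r^{-1})|_M^2\circ T_r,\qquad\hat\cE_r(u)=\cE_r(u\circ T_r^{-1})=\int\Gamma_r(u)\,d\hat\nu_r .
\]
The quantity $\Gamma_r(u)^{1/2}$ is the supremum of $\langle Du,h\rangle$ over those $h$ for which $DT_r\,h$ is in the unit ball of $H_N$ if $M=\Id$, or of $H^1$ if $M=A^{-1}$. By \eqref{eq:T},
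\begin{equation}\label{eq:Gamma}
e^{-C\delta^{2/5}}\Gamma_\delta(u)\le\Gamma_r(u)\le e^{C\delta^{2/5}}\Gamma_\delta(u),\quad r\le\delta,\qquad\Gamma_1(u)=|Du|_M^2 .
\end{equation}

\begin{proposition}\label{prop:forms}
Each form $(\hat\cE_r,\cC)$ is closable in $L^2(\hat\nu_r)$. Call $\cD_r$ the domain of its closure. Let $\delta\in[\eps,1]$ with $\delta>0$, let $\chi=\chi_{\eps,\delta}$, and let $\{q,r\}=\{\eps,\delta\}$. Then, for $u\in\cC$, we have $\chi u\in\cD_q$ and
\begin{equation}\label{eq:compare}
\hat\cE_q(\chi u)^{1/2}\le(1+C\delta^\alpha)\,\hat\cE_r(u)^{1/2}+\omega(\delta)\|u\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
\textit{First step.} For $r>0$, the density of $\hat\nu_r$ with respect to $\gamma$ is bounded above and below. By \eqref{eq:Gamma}, the form is closable, and $\cD_r$ is the Gaussian Sobolev space $\mathbb D$ associated with $\int|Du|_M^2\,d\gamma$.

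Let $r=\eps=0$. Take $u_n\in\cC$ such that $u_n\to0$ in $L^2(\hat\nu_0)$ and $M^{1/2}Du_n\to\Xi$ in $L^2(\hat\nu_0;H)$. By \eqref{eq:Gamma}, it suffices to show that $\Xi=0$. Replacing $u_n$ by $\arctan u_n$, we may assume that the sequence is uniformly bounded. Fix $\delta>0$. By \eqref{eq:cut2} with $q=\delta$, the family $(\chi_{s,\delta})_{s>0}$ is bounded in $\mathbb D$, so that $\chi=\chi_{0,\delta}\in\mathbb D$. By \eqref{eq:cut1}, we have $\gamma\le C_\delta\hat\nu_0$ on $\{\chi>0\}$. Hence $\chi u_n\to0$ in $L^2(\gamma)$, and
\[
M^{1/2}D(\chi^2u_n)=\chi^2M^{1/2}Du_n+2\chi u_nM^{1/2}D\chi\longrightarrow\chi^2\,\Xi\quad\text{in }L^2(\gamma;H).
\]
The Gaussian gradient being closed, $\Xi=0$ on $\{\chi>0\}$. As $\hat\nu_0(\chi=0)\le\omega(\delta)$, we conclude by letting $\delta\searrow0$.

\textit{Second step.} For $s\in[\eps,\delta]$ with $s>0$, the Leibniz rule and \eqref{eq:cut2} give
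\[
\hat\cE_q(\chi_{s,\delta}u)^{1/2}\le\Bigl(\int\chi_{s,\delta}^2\,\Gamma_q(u)\,d\hat\nu_q\Bigr)^{1/2}+\omega(\delta)\|u\|_\infty .
\]
If $\eps>0$, we take $s=\eps$. If $\eps=0$, we let $s\searrow0$ and use the lower semicontinuity of the closed form. In both cases, \eqref{eq:compare} follows from \eqref{eq:cut1} and \eqref{eq:Gamma}.
\end{proof}

In particular, $(\cE,\cC)$ is closable. We denote by $\cQ^r_t$ and $\hat\cQ^r_t$ the Markov semi-groups of the closures of $\cE_r$ and $\hat\cE_r$. They are related by $(\cQ^r_tf)\circ T_r=\hat\cQ^r_t(f\circ T_r)$.

\subsection{Proof of Theorem \ref{thm:erg}}
Let $\eta>0$ be smaller than the exponent $c$ in the term $\omega(\delta)$ of \eqref{eq:compare}. Constants may now depend on $\eta$.

\textit{First step.} Let $s\in[\eps,1]$ and $0<\delta\le s$. We show that, for $f\in\mathbb D$ with $|f|\le1$,
\begin{equation}\label{eq:wp1}
\Var_{\nu_s}(f)\le C\exp(2\delta^{-\eta})\,\cE_s(f)^{1/2}+C\delta .
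\end{equation}
The estimates \eqref{eq:dens} and $\bar V_s\prec1$ hold a fortiori with $L=\log(e/\delta)$. Let $\zeta=\vartheta(\delta^\eta\bar V_s)$. By \eqref{eq:tail}, $\gamma(\zeta<1)\le\omega(\delta)$. Also, $\|D\zeta\|\le C\delta^{-2}\mathbf 1_{\{\zeta<1\}}$, and $d\gamma/d\nu_s\le\exp(2\delta^{-\eta}+CL^C)$ on $\{\zeta>0\}$. Put $\kappa=\gamma(\zeta f)$. The Gaussian Poincar\'e inequality, applied to $\zeta f$, yields
\[
\|f-\kappa\|_{L^2(\gamma)}\le\exp(\delta^{-\eta}+CL^C)\,\cE_s(f)^{1/2}+\omega(\delta).
\]
On the other hand, $\Var_{\nu_s}(f)\le2\nu_s(|f-\kappa|)\le2\exp(CL^C)\|f-\kappa\|_{L^2(\gamma)}$. This proves \eqref{eq:wp1}.

\textit{Second step.} We deduce that, for every $\delta\in(0,1]$ and every $f\in\cC$ with $|f|\le1$,
\begin{equation}\label{eq:wp2}
\Var_{\nu_\eps}(f)\le C\exp(2\delta^{-\eta})\,\cE_\eps(f)^{1/2}+C\delta^\alpha .
\end{equation}
If $\delta\le\eps$, this is \eqref{eq:wp1} with $s=\eps$. Otherwise, let $\tilde f=(\chi_{\eps,\delta}\cdot f\circ T_\eps)\circ T_\delta^{-1}$. By \eqref{eq:TV} and \eqref{eq:cut2}, $\Var_{\nu_\eps}(f)\le\Var_{\nu_\delta}(\tilde f)+C\delta^\alpha$. We apply \eqref{eq:wp1} to $\tilde f$ with $s=\delta$, and we bound $\cE_\delta(\tilde f)$ by \eqref{eq:compare}. By the choice of $\eta$, the last term of \eqref{eq:compare} contributes at most $C\delta$.

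By approximation and truncation, \eqref{eq:wp2} extends, with another constant, to all $f$ in the domain of the closure such that $|f|\le1$. For a Borel function with $|f|\le1$, the spectral theorem gives $\cE_\eps(\cQ^\eps_tf)\le1/t$. For $t\ge e^8$, we choose $\delta$ such that $8\delta^{-\eta}=\log t$, and we get
\[
\Var_{\nu_\eps}(\cQ_t^\eps f)\le Ct^{-1/4}+C(\log t)^{-\alpha/\eta}.
\]
Since $\eta$ is arbitrarily small, this is the required bound. Finally, if $\cE(f)=0$, all the truncations of $f$ have zero energy, and they are constant by \eqref{eq:wp2}. \qed

\subsection{Distance between the dynamics at two scales}
Fix times $t_1,\dots,t_n>0$ and bounded Lipschitz functions $f_0,\dots,f_n$ on $H$. Consider the correlation
\[
\cK_r^{N,\eps}=\int f_0\,\cQ^r_{t_1}\bigl(f_1\,\cQ^r_{t_2}(f_2\cdots\cQ^r_{t_n}f_n)\bigr)\,d\nu_r .
\]

\begin{proposition}\label{prop:corr}
As $\delta\searrow0$, $\cK^{N,\eps}_\eps-\cK^{N,\eps}_\delta$ tends to $0$, uniformly in $N$ and in $\eps\in[1/N,\delta]$, the case $(N,\eps)=(\infty,0)$ being included.
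\end{proposition}

\begin{proof}
Write $\|\cdot\|_r$ for the norm of $L^2(\hat\nu_r)$. By \eqref{eq:TV}, for bounded $u$, the quantities $\|u\|_\eps^2$ and $\|u\|_\delta^2$ differ by at most $C\delta^\alpha\|u\|_\infty^2$. We use this fact repeatedly.

Let $f$ be Borel with $|f|\le1$, and let $\mathcal G_rf=\int_0^\infty e^{-t}\hat\cQ^r_tf\,dt$, of which we take a version bounded by $1$. It minimizes $\cJ_r(u)=\hat\cE_r(u)+\|u-f\|_r^2$ over $\cD_r$. Moreover,
\begin{equation}\label{eq:convex}
\min\cJ_r\le1,\qquad\|u-\mathcal G_rf\|_r^2\le\cJ_r(u)-\min\cJ_r .
\end{equation}
For $r\in\{\eps,\delta\}$, choose $u_r\in\cC$ with $\cJ_r(u_r)\le\min\cJ_r+\delta^\alpha$. Composing with a smooth contraction that fixes $[-1,1]$, we may assume that $|u_r|\le2$. By Proposition \ref{prop:forms} and \eqref{eq:cut2}, with $\chi=\chi_{\eps,\delta}$,
\[
\cJ_q(\chi u_r)\le\min\cJ_r+C\delta^\alpha,\qquad\{q,r\}=\{\eps,\delta\}.
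\]
So the two minima differ by at most $C\delta^\alpha$. By \eqref{eq:convex}, both $\|\chi u_\eps-\mathcal G_\delta f\|_\delta^2$ and $\|u_\eps-\mathcal G_\eps f\|_\eps^2$ are at most $C\delta^\alpha$. Therefore $\|\mathcal G_\eps f-\mathcal G_\delta f\|_\eps\le C\delta^{\alpha/2}$. Since $\mathcal G_\eps$ is a contraction of $L^2(\hat\nu_\eps)$, an induction gives
\[
\|\mathcal G_\eps^jf-\mathcal G_\delta^jf\|_\eps\le Cj\,\delta^{\alpha/2},\qquad j\ge1 .
\]
For $t>0$, the function $z\mapsto e^{-tz}$ is a uniform limit on $[0,\infty)$ of polynomials in $(1+z)^{-1}$. By the spectral theorem,
\[
\sup_{|f|\le1}\|\hat\cQ^\eps_tf-\hat\cQ^\delta_tf\|_\eps\longrightarrow0\quad\text{as }\delta\searrow0,
\]
uniformly in $N$ and $\eps$. Now express $\cK_r^{N,\eps}$ in terms of $\hat\nu_r$, $\hat\cQ^r$ and the functions $f_i\circ T_r$. By \eqref{eq:T}, $f_i\circ T_\eps-f_i\circ T_\delta$ tends to $0$ uniformly. We conclude by changing the factors one at a time.
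\end{proof}

\subsection{End of the proof of Theorems \ref{thm:conv} and \ref{thm:chain}}
Let $(N,\eps)\to(\infty,0)$ with $\eps>0$, under Assumption \textbf{(A)}. This covers both statements.

\textit{First step: finite-dimensional distributions.} Fix $\delta>0$. The number $\cK_\delta^{N,\eps}$ is a correlation of the stationary solution of \eqref{eq:sde} with the kernel $\phi_\eps*p_{\delta-\eps}$. This kernel converges to $gp_\delta$, uniformly and with all its derivatives.

Assume that $M=\Id$. Construct the stationary OU processes $Z^N$ for all $N$ with the same normalized initial coefficients and the same Brownian motions on each mode. By \eqref{eq:eigen}, $Z_t^N\to Z_t^\infty$ in $L^2(\Omega;H)$ for every $t$, and the heat semi-groups, composed with the projections on $H_N$, converge strongly. The drifts $DV_\delta$ are restrictions to $H_N$ of maps on $H$ that are uniformly bounded, uniformly Lipschitz and uniformly convergent. By Gronwall's lemma, the solutions of
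\[
X_t=Z^N_t-\int_0^tS_{t-\tau}DV_\delta(X_\tau)\,d\tau
\]
converge in $L^2(\Omega;H)$ at each time. The stationary law is obtained by weighting with $e^{-V_\delta(Z_0^N)}/\gamma(e^{-V_\delta})$, which is bounded and converges in probability. Hence $\cK_\delta^{N,\eps}\to\cK_\delta^{\infty,0}$. If $M=A^{-1}$, only the kernel varies, and Gronwall's lemma applies directly to \eqref{eq:sde}.

Applying Proposition \ref{prop:corr} to both $(N,\eps)$ and $(\infty,0)$, and letting $\delta\searrow0$, we obtain
\begin{equation}\label{eq:fdd}
\cK_\eps^{N,\eps}\longrightarrow\cK_0^{\infty,0}=\int f_0\,\cQ_{t_1}\bigl(f_1\cdots\cQ_{t_n}f_n\bigr)\,d\nu .
\end{equation}

\textit{Second step: increments in the label.} Let $x\ne y$ be in $I_N\cup\{0\}$, let $u=|x-y|$ and $z\ge1$, and put $\delta=u/z$ and $s=\max(\delta,\eps)$. Then
\[
\nu_\eps\bigl(|X(x)-X(y)|>zu^{1/3}+C\delta^{9/10}\bigr)\le C\nu_s\bigl(|X(x)-X(y)|>zu^{1/3}\bigr)+\omega(\delta).
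\]
This is obvious if $s=\eps$, and it follows from \eqref{eq:T}, \eqref{eq:push} and Lemma \ref{lem:cut} otherwise. By \eqref{eq:dens}, the right-hand side is at most
\[
C\exp\bigl(C\log^C(ez/u)-cz^2u^{-1/3}\bigr)+\omega(u/z)\le C\exp(-z^c).
\]
Since $\delta^{9/10}\le u^{1/3}$, we get $\|X(x)-X(y)\|_{L^p(\nu_\eps)}\le C_p|x-y|^{1/3}$ for every $p\ge1$.

\textit{Third step: increments in time.} We use the time reversal argument of \cite{LZ}. Let $X=X^{N,\eps}$, let $h$ be in the domain of $A$, and let $0<t'-t\le1$. The random variable
\[
\langle X_{t'}-X_t,h\rangle+\int_t^{t'}\bigl(\langle X_\tau,AMh\rangle+\langle DV(X_\tau),Mh\rangle\bigr)d\tau
\]
is centered Gaussian with variance at most $C(t'-t)\|h\|^2$. By reversibility, the same is true when the sign of the first term is changed. Subtracting, we get
\[
\|\langle X_{t'}-X_t,h\rangle\|_{L^p}\le C_p(t'-t)^{1/2}\|h\| ,
\]
and this extends to all $h\in H_N$. On each coordinate, take for $h$ the indicator of $\{y\in I_N:|y-x|\le(t'-t)^{1/2}\}$, normalized to have integral $1$. Then $\|h\|\le C(t'-t)^{-1/4}$. With the second step, we obtain $\|X_{t'}(x)-X_t(x)\|_{L^p}\le C_p(t'-t)^{1/6}$.

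\textit{Conclusion.} These bounds pass to the linear interpolations, which vanish at $x=0$. By Kolmogorov's criterion, their laws are tight in $C([0,\infty)\times[0,1];\R^3)$. By the second step, the interpolation and the step function differ by $O(N^{-1/3})$ in $L^2(\Omega;H)$ at each time. So \eqref{eq:fdd} identifies the finite-dimensional distributions of any limit point. They are those of the stationary Markov process with marginal law $\nu$ and semi-group $(\cQ_t)_{t\ge0}$, which is reversible because $\cQ_t$ is symmetric. \qed

\end{document}
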